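\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}

\begin{document}

\title[On closed self-shrinkers in $\mathbb R^4$]{On self-shrinking spheres, projective planes and Klein bottles in $\mathbb R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Four is the least dimension of a Euclidean space in which a closed nonorientable surface embeds. We prove that the projective plane and the Klein bottle embed into $\mathbb R^4$ as self-shrinkers of the mean curvature flow. We also construct immersed self-shrinking spheres in $\mathbb R^4$ that lie in no hyperplane. Together with the round sphere, they represent every regular homotopy class except the two with normal Euler number $\pm2$. The surfaces are invariant under a circle action, and the main estimate is a monotonicity property of one component of their Gauss map.
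\end{abstract}

\maketitle

\section{Introduction}

Self-shrinkers are the surfaces that contract homothetically under the mean curvature flow. By Huisken's monotonicity formula \cite{Hu} they model the singularities of the flow, so it is a basic problem to decide which topological types they can have. Much is known for closed surfaces of small genus in $\mathbb R^3$. Angenent \cite{An} found an embedded torus, and Brendle \cite{Br} proved that an embedded self-shrinking sphere is round. Immersed spheres that are not round were constructed by Drugan \cite{D} and by Drugan and Kleene \cite{DK}. We refer to \cite{DLN} for a survey.

Two new phenomena are topologically possible in $\mathbb R^4$. Closed nonorientable surfaces can be embedded, and immersed spheres fall into infinitely many regular homotopy classes, distinguished by the normal Euler number \cite{Sm}. This leads to two questions.
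\begin{itemize}
\item[(1)] Is there a closed, embedded, nonorientable self-shrinker in $\mathbb R^4$?
\item[(2)] Is there a self-shrinking sphere in $\mathbb R^4$ that lies in no hyperplane? If so, which regular homotopy classes contain one?
\end{itemize}
To our knowledge both questions have been open. The classical sources of examples in $\mathbb R^4$ are minimal surfaces of a round $3$-sphere and Lagrangian surfaces. A minimal sphere in $S^3$ is an equator \cite{Al}, and a closed nonorientable surface in $S^3$, such as Lawson's Klein bottle \cite{La}, must intersect itself. There are many Lagrangian self-shrinking tori and Klein bottles \cite{Anc}, \cite{LW2}, \cite{CL}, but no such sphere \cite{Smo}, and no Lagrangian Klein bottle in $\mathbb R^4$ is embedded \cite{Sh}. The closest earlier examples are the Veronese projective plane, which spans $\mathbb R^5$, and the noncompact embedded M\"obius band of Lee and Wang \cite{LW1}. Braxton, Lee and Zhu \cite{BLZ} recently proved that the latter is $F$-stable. Lower bounds for the entropy of self-shrinking spheres and projective planes are known in every codimension; see \cite{W} and the theorem of Bernstein quoted there.

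In this article we answer (1) affirmatively: both the projective plane and the Klein bottle are embedded self-shrinkers in $\mathbb R^4$ (Theorem \ref{embedded}). Concerning (2), for every integer $q\ge2$ we construct a self-shrinking sphere with normal Euler number $2q$ that lies in no hyperplane (Theorem \ref{spheres}). It follows that every regular homotopy class with normal Euler number other than $\pm2$ contains a self-shrinker (Corollary \ref{classes}). We do not decide the two remaining classes. Our spheres have self-intersections, so we also do not decide whether Brendle's theorem for embedded spheres holds in $\mathbb R^4$.

Like the examples of Lawson and of Lee and Wang, our surfaces are swept out by a plane curve under a circle action on $\mathbb C^2$. We find the curves by the shooting method, as in \cite{An} and \cite{D}. The difficulty is to prevent the curve from escaping to infinity, as the profile of the M\"obius band does. For this we use the splitting of the Gauss map into two components with values in spheres. We show that the second component moves monotonically from the equator to a pole in finite time (Proposition \ref{pole}). The proof follows the ratio of one singular value of the differential of this component to the mean curvature, in the spirit of Huisken's use of the ratio $|A|/H$ in \cite{Hu}.

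Section 2 recalls the self-shrinker equation and the degree formulas for the Gauss map. In Section 3 we write down the equations of an invariant self-shrinker and compute its Gauss map. Section 4 contains the monotonicity argument, and Section 5 the shooting argument. In Section 6 we close up the surfaces, prove Theorems \ref{embedded} and \ref{spheres}, and compare the result with two explicit solutions.

\section{Preliminaries}

\subsection{Self-shrinkers}
Let $F:M\to\mathbb R^4$ be a smooth immersion of a surface, and let $\vec H=\Delta F$ be its mean curvature vector, where $\Delta$ is the Laplacian of the induced metric. We call $F$ a {\it self-shrinker} if
$$\vec H=-F^{\perp}.$$
In this case $\sqrt{-2\tau}\,F(M)$, $\tau<0$, moves by mean curvature. Let $(u_1,u_2)$ be conformal coordinates, and put $\rho=|F_{u_1}|=|F_{u_2}|$. Then the equation reads
\begin{equation}\label{pde}
F_{u_1u_1}+F_{u_2u_2}=-\rho^2F+\langle F,F_{u_1}\rangle F_{u_1}+\langle F,F_{u_2}\rangle F_{u_2}.
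\end{equation}

\subsection{The components of the Gauss map}
Suppose that $M$ is oriented, and let $(e_1,e_2)$ be a positive orthonormal tangent frame. Write
$$e_1\wedge e_2=g_1+g_2,$$
where $g_1$ is self-dual and $g_2$ is anti-self-dual. Each $g_i$ takes values in a $2$-sphere of radius $1/\sqrt2$. For suitable fixed orientations of these spheres, the Jacobians of $g_1$ and $g_2$ are $\frac12(K+K^N)$ and $\frac12(K-K^N)$, where $K$ and $K^N$ are the Gaussian and normal curvatures (see \cite{HO}, or \cite[Theorem 2]{DHS}). So, for closed $M$,
\begin{equation}\label{degrees}
\deg g_1+\deg g_2=\chi(M),\qquad \deg g_1-\deg g_2=\chi^{\perp}(F),
\end{equation}
where $\chi^\perp(F)$ is the Euler number of the normal bundle; see also \cite{CS}.

The number $\chi^\perp(F)$ is even, and it changes sign when $F$ is composed with a reflection of $\mathbb R^4$. By a theorem of Smale \cite{Sm}, two immersions of $S^2$ into $\mathbb R^4$ are regularly homotopic if and only if their normal Euler numbers agree.

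\section{Invariant self-shrinkers and their Gauss map}

From now on $q\ge2$ is a fixed integer and $p=q-1$. Given a plane curve $(x(t),y(t))$, we set
\begin{equation}\label{ansatz}
F(t,\varphi)=\left(x(t)e^{i\varphi},\,y(t)e^{iq\varphi}\right)\in\mathbb C^2=\mathbb R^4,\qquad \varphi\in\mathbb R/2\pi\mathbb Z,
\end{equation}
and we use the notation
$$r=\sqrt{x^2+y^2},\qquad \rho=\sqrt{x^2+q^2y^2},\qquad S=xx'+yy',\qquad N=yx'-xy'.$$
Since $F_\varphi$ has length $\rho$ and is orthogonal to $F$ and $F_t$, the map $F$ is conformal if and only if
\begin{equation}\label{conformal}
x'^2+y'^2=\rho^2,
\end{equation}
and then (\ref{pde}) becomes
\begin{equation}\label{ode}
x''=Sx'+(1-\rho^2)x,\qquad y''=Sy'+(q^2-\rho^2)y.
\end{equation}

\begin{defn}
For $b>0$, the profile curve $\gamma_b=(x,y)$ is the solution of (\ref{ode}) with
$$x(0)=0,\qquad y(0)=b,\qquad x'(0)=qb,\qquad y'(0)=0.$$
\end{defn}

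\begin{prop}\label{basic}
The curve $\gamma_b$ is defined on $\mathbb R$, satisfies (\ref{conformal}) and avoids the origin. The function $x$ is odd and $y$ is even. In particular, (\ref{ansatz}) is a self-shrinking immersion of the cylinder.
\end{prop}

\begin{proof}
By (\ref{ode}), the function $D=x'^2+y'^2-\rho^2$ satisfies $D'=2SD$. As $D(0)=0$, we get (\ref{conformal}). Hence $|\gamma_b'|=\rho\le qr$. So the solution can neither blow up nor reach the origin in finite time. Finally, $(-x(-t),y(-t))$ solves the same initial value problem.
\end{proof}

Along $\gamma_b$, each equation in (\ref{ode}) is a linear second order equation for a function that is not identically zero. Therefore all zeros of $x$ and of $y$ are simple.

We define continuous angles $\omega$, $\theta$ by
$$x+iqy=\rho e^{i\omega},\qquad x'+iy'=\rho e^{i\theta},\qquad \omega(0)=\frac\pi2,\qquad\theta(0)=0,$$
and we put
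$$\alpha=\theta+\omega,\qquad \beta=\theta-\omega.$$
These two functions are the polar angles of the components of the Gauss map.

\begin{prop}\label{gauss}
There are constant unit bivectors $X_1$, $Y_1$, and unit bivectors $X_2(\varphi)\perp X_1$, $Y_2(\varphi)\perp Y_1$ that run along great circles with constant speeds $q+1$ and $q-1$, respectively, such that
$$\sqrt2\,g_1=\cos\beta\,X_1-\sin\beta\,X_2,\qquad \sqrt2\,g_2=\cos\alpha\,Y_1+\sin\alpha\,Y_2.$$
\end{prop}

\begin{proof}
Consider the positive orthonormal frame $E_1=(e^{i\varphi},0)$, $E_2=iE_1$, $E_3=(0,e^{iq\varphi})$, $E_4=iE_3$, and write $E_{jk}=E_j\wedge E_k$. Put
$$X_1=\frac{E_{12}+E_{34}}{\sqrt2},\quad X_2=\frac{E_{14}+E_{23}}{\sqrt2},\quad Y_1=\frac{E_{12}-E_{34}}{\sqrt2},\quad Y_2=\frac{E_{14}-E_{23}}{\sqrt2}.$$
The bivectors $X_j$ are self-dual and the bivectors $Y_j$ are anti-self-dual. The formulas follow by taking the exterior product of
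$$F_t/\rho=\cos\theta\,E_1+\sin\theta\,E_3\quad\text{and}\quad F_\varphi/\rho=\cos\omega\,E_2+\sin\omega\,E_4.$$
The bivectors $E_{12}$ and $E_{34}$ do not depend on $\varphi$, while
$$\sqrt2\,\partial_\varphi X_2=(q+1)(E_{24}-E_{13}),\qquad \sqrt2\,\partial_\varphi Y_2=(1-q)(E_{24}+E_{13}).$$
\end{proof}

We shall work mostly with $\alpha$.

\begin{lemma}
Along $\gamma_b$ the following identities hold:
\begin{gather}
\rho^2\sin\alpha=xy'+qyx',\label{sin}\\
N\cos\alpha+S\sin\alpha=(q+1)xy,\label{id1}\\
N\sin\alpha-S\cos\alpha=qy^2-x^2,\label{id2}\\
\alpha'=p\sin\alpha-N,\label{alpha}\\
N'=SN-(q^2-1)xy.\label{N}
\end{gather}
\end{lemma}

\begin{proof}
We have $\rho^2e^{i\alpha}=(x+iqy)(x'+iy')$, which gives (\ref{sin}). Multiplying by $S+iN=(x+iy)(x'-iy')$ and using (\ref{conformal}), we obtain
$$(S+iN)e^{i\alpha}=(x+iy)(x+iqy).$$
The imaginary and real parts of this equation are (\ref{id1}) and (\ref{id2}). By (\ref{ode}),
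$$\theta'=\frac{x'y''-y'x''}{\rho^2}=-N+\frac{q^2yx'-xy'}{\rho^2},\qquad \omega'=\frac{q(xy'-yx')}{\rho^2}.$$
Their sum is (\ref{alpha}), by (\ref{sin}). Lastly, $N'=yx''-xy''$, so (\ref{N}) follows from (\ref{ode}).
\end{proof}

\section{Monotonicity of the second component of the Gauss map}

By Proposition \ref{gauss}, one singular value of $d(\sqrt2\,g_2)$ is $p|\sin\alpha|/\rho$, whereas $|\vec H|=|F^\perp|=|N|/\rho$. Where $N\neq0$ we consider the signed ratio
$$v=\frac{p\sin\alpha}{N}.$$
Then (\ref{alpha}) takes the form
\begin{equation}\label{alphav}
\alpha'=-(1-v)N.
\end{equation}
The derivative of $v$ is governed by the smooth function
$$Q=pN\sin\alpha\cos\alpha+(q+1)xy\,\alpha'.$$

\begin{lemma}\label{Qlemma}
We have
\begin{equation}\label{Q}
Q'=SQ+2\alpha'\sin\alpha\left(qr^2-pS\cos\alpha\right).
\end{equation}
Moreover, where $N\ne0$,
\begin{equation}\label{v}
v'=\frac{pQ}{N^2}=p(2v-1)\cos\alpha-v(1-v)S.
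\end{equation}
\end{lemma}

\begin{proof}
Since $q^2-1=p(q+1)$, equations (\ref{id1}), (\ref{alpha}) and (\ref{N}) give
\begin{equation}\label{second}
N'=-S\alpha'-pN\cos\alpha,\qquad \alpha''=S\alpha'+p^2\sin\alpha\cos\alpha.
\end{equation}
We differentiate $Q$, using (\ref{N}) for $N'$ and (\ref{second}) for $\alpha''$. The two terms containing $xy\sin\alpha\cos\alpha$ cancel, and we are left with
$$Q'=SQ+\alpha'\left(pN\cos2\alpha+(q+1)(xy)'\right).$$
By (\ref{sin}), $(q+1)(xy)'=2\rho^2\sin\alpha-pN$. Thus
$$Q'=SQ+2\alpha'\sin\alpha\left(\rho^2-pN\sin\alpha\right).$$
By (\ref{id2}), $\rho^2-pN\sin\alpha=qr^2-pS\cos\alpha$. This proves (\ref{Q}).

Next, (\ref{second}) and (\ref{id1}) give
$$\frac{N^2v'}{p}=N\alpha'\cos\alpha-N'\sin\alpha=(N\cos\alpha+S\sin\alpha)\alpha'+pN\sin\alpha\cos\alpha=Q.$$
Substituting (\ref{alphav}) and $p\sin\alpha=vN$ in the third expression, we get the second equality in (\ref{v}).
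\end{proof}

\begin{prop}\label{pole}
Let $b\ge\sqrt2$. There is $t_0\in(0,\infty)$ such that $\alpha$ decreases strictly from $\pi/2$ to $0$ on $[0,t_0]$. On $(0,t_0]$ we have
$$x>0,\qquad y>0,\qquad y'<0,\qquad N>0,\qquad 0\le v<\frac12.$$
\end{prop}

\begin{proof}
At $t=0$ we have
$$\alpha=\frac\pi2,\qquad S=0,\qquad N=qb^2,\qquad v=v_0:=\frac{p}{qb^2}<\frac12,\qquad Q=0.$$
So $\alpha'(0)<0$ by (\ref{alphav}), and $Q'(0)<0$ by (\ref{Q}). Let $(0,t_0)$ be the maximal interval on which $\alpha>0$, $N>0$ and $Q<0$. On this interval $v$ decreases, by (\ref{v}). Hence $\alpha'<0$, and consequently
$$0<\alpha<\frac\pi2,\qquad 0<v<v_0.$$
By (\ref{sin}), $(q+1)yx'=\rho^2\sin\alpha+N>0$. So $y$ and $x'$ stay positive on $(0,t_0)$, and $x>0$ there. Also,
\begin{equation}\label{xqy}
(x^qy)'=x^{q-1}\rho^2\sin\alpha>0.
\end{equation}

We claim that $t_0<\infty$. The function $U=e^{r^2/2}v/(1-v)$ is positive on $(0,t_0)$. Since $(r^2/2)'=S$, equation (\ref{v}) gives
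$$U'=e^{r^2/2}\,\frac{p(2v-1)\cos\alpha}{(1-v)^2}\le-p(1-2v_0)\cos\alpha.$$
As $\cos\alpha$ is positive and increasing, $U$ cannot stay positive forever. The claim follows.

By (\ref{xqy}), both $x(t_0)$ and $y(t_0)$ are positive. If $N(t_0)=0$, then the inequalities $0\le p\sin\alpha\le v_0N$ force $\sin\alpha(t_0)=0$, which contradicts (\ref{id1}). So $N(t_0)>0$.

Suppose that $\alpha(t_0)>0$. Then $Q(t_0)=0$ by maximality, and (\ref{v}) gives
$$v(1-v)S=p(2v-1)\cos\alpha<0\quad\text{at }t_0.$$
Hence $S(t_0)<0$, and (\ref{Q}) shows that $Q'(t_0)<0$. This is impossible, because $Q<0$ on $(0,t_0)$ and $Q(t_0)=0$. Therefore $\alpha(t_0)=0$.

It remains to show that $y'<0$. We have $y''(0)=q^2b(1-b^2)<0$. Suppose that $y'$ has a first zero in $(0,t_0]$. At that point $y''\ge0$, so $\rho\le q$ by (\ref{ode}). Moreover $x'=\rho$, $N=y\rho$ and $\sin\alpha=qy/\rho$. Thus
$$v=\frac{pq}{\rho^2}\ge\frac pq\ge\frac12,$$
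a contradiction.
\end{proof}

\section{The five types of profile curves}

In this section $b$ ranges over $I=[\sqrt2,\infty)$, with its relative topology. Let $(0,T)$, $T=T(b)$, be the maximal interval on which
\begin{equation}\label{region}
x>0,\qquad y>0,\qquad y'<0.
\end{equation}
By Proposition \ref{pole}, $t_0<T\le\infty$. On $(0,T)$ we have
\begin{equation}\label{angles}
0<\omega<\frac\pi2,\qquad-\pi<\theta<0.
\end{equation}

\begin{lemma}\label{signs}
The function $W=e^{-r^2/2}N$ decreases strictly on $(0,T)$. For $t\in(t_0,T)$ we have $\alpha(t)<0$. If in addition $N(t)>0$, then $\alpha(t)>-\pi$.
\end{lemma}

\begin{proof}
By (\ref{N}), $W'=-(q^2-1)e^{-r^2/2}xy<0$. At a zero of $\alpha$ in $(0,T)$, equations (\ref{id1}) and (\ref{alpha}) give $\alpha'=-(q+1)xy<0$. So $t_0$ is the only zero, and $\alpha<0$ after it. If $N(t)>0$, then $N>0$ on $(0,t]$, and (\ref{id1}) excludes the value $\alpha=-\pi$ on this interval.
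\end{proof}

Recall that $y$ cannot vanish together with $x$ or with $y'$. Hence every $b\in I$ has exactly one of the following {\it types}.
\begin{itemize}
\item[(A)] $T<\infty$, $x(T)=0$ and $y'(T)<0$.
\item[(B)] $T<\infty$ and $y(T)=0$.
\item[(C)] $T<\infty$, $y'(T)=0$ and $x(T)>0$.
\item[(K)] $T<\infty$ and $x(T)=y'(T)=0$.
\item[(P)] $T=\infty$.
\end{itemize}
For $q=2$, the last two types will give the Klein bottle and the projective plane.

\begin{lemma}\label{origin}
If $b$ has type $(\mathrm P)$, then $N>0$ on $[0,\infty)$. Moreover, there is $c>0$ such that, as $t\to\infty$,
$$\theta\to-\pi,\qquad\omega\to0,\qquad e^tx\to c,\qquad e^ty\to0,\qquad e^t\rho\to c.$$
\end{lemma}

\begin{proof}
Suppose that $N\le0$ at some positive time. By Lemma \ref{signs} there is $\varepsilon>0$ such that $N\le W\le-\varepsilon$ for all large $t$. Then $yx'=N+xy'\le-\varepsilon$, so $x'\le-\varepsilon/b$. This contradicts $x>0$.

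Thus $N>0$, and $\delta=\alpha+\pi$ lies in $(0,\pi)$ for $t>t_0$. By (\ref{alpha}), $\delta'<-p\sin\delta$. So $e^{pt}\tan(\delta/2)$ decreases, and $\delta=O(e^{-pt})$. By (\ref{angles}), $\delta$ is the sum of the positive functions $\theta+\pi$ and $\omega$. Hence both are $O(e^{-pt})$, and
$$\frac{x'}{x}=\frac{\cos\theta}{\cos\omega}=-1+O(e^{-2pt}).$$
It follows that $e^tx$ has a finite positive limit. The other limits follow from $x=\rho\cos\omega$ and $qy=\rho\sin\omega$.
\end{proof}

\begin{lemma}\label{open}
The values of each of the types $(\mathrm A)$, $(\mathrm B)$, $(\mathrm C)$ form an open subset of $I$. A value of type $(\mathrm K)$ is not a limit of values of type $(\mathrm B)$. A value of type $(\mathrm P)$ is not a limit of values of type $(\mathrm A)$.
\end{lemma}

\begin{proof}
Fix $b_*\in I$. The curve $\gamma_b$ depends smoothly on $b$, and $x'(0)>0$, $y(0)>0$, $y''(0)<0$. So, given $t_1<T(b_*)$, we have $T(b)>t_1$ for all $b$ near $b_*$.

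For the first three types, exactly one of the functions $x$, $y$, $y'$ vanishes at $T$. Openness follows once we know that this zero is simple, and only type (C) needs an argument. In that case $\theta(T)\in\{0,-\pi\}$ and $\omega(T)>0$. Since $\alpha(T)\le0$, we get $\theta(T)=-\pi$, that is, $x'(T)<0$. If $y''(T)=0$, then differentiating (\ref{ode}) gives $y'''(T)=-2xx'y>0$. Then $y'>0$ just before $T$, contrary to (\ref{region}). So the zero is simple.

Let $b_*$ have type (K). For a small $\varepsilon>0$, the function $y$ is positive on $[0,T(b_*)+\varepsilon]$, and $x$ is negative at the right end of this interval. Both conditions persist for $b$ near $b_*$, and they exclude type (B).

Let $b_*$ have type (P). By Lemma \ref{origin} there is $t_1>0$ such that
$$\alpha(t_1)<-\frac{3\pi}4,\qquad qr(t_1)^2<\frac12.$$
For $b$ near $b_*$ the same inequalities hold and $T(b)>t_1$. Suppose that such a value $b$ has type (A). Then $\omega(T)=\pi/2$, so $\alpha(T)\ge-\pi/2$. Let $t_2\in(t_1,T)$ be the first time after $t_1$ at which $\alpha=-3\pi/4$. On $[t_1,t_2]$ we have $-\pi<\theta<-3\pi/4$, so $x$, $y$ and $r$ decrease. Therefore, at $t_2$,
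$$|N|\le r\rho\le qr^2<\frac12,\qquad \alpha'=-\frac p{\sqrt2}-N<0.$$
This contradicts the choice of $t_2$.
\end{proof}

We now determine the types at the two ends of $I$.

\begin{lemma}\label{circle}
The value $b=\sqrt2$ has type $(\mathrm B)$.
\end{lemma}

\begin{proof}
Let $\psi$ solve $\psi'=(\sin^2\psi+q^2\cos^2\psi)^{1/2}$ with $\psi(0)=0$, and put $(x,y)=\sqrt2(\sin\psi,\cos\psi)$. Then $S=0$, $\rho^2=2\psi'^2$ and $\psi''=(1-q^2)\sin\psi\cos\psi$. Hence
\begin{align*}
x''&=\left((1-q^2)\cos^2\psi-\psi'^2\right)x=(1-\rho^2)x,\\
y''&=\left((q^2-1)\sin^2\psi-\psi'^2\right)y=(q^2-\rho^2)y.
\end{align*}
So this circle is $\gamma_{\sqrt2}$. It satisfies (\ref{region}) until $\psi=\pi/2$, where $y=0$.
\end{proof}

\begin{lemma}\label{large}
Every sufficiently large $b$ has type $(\mathrm A)$.
\end{lemma}

\begin{proof}
Consider a large value $b$ that does not have type (A). Then $y$ takes every value in $(1,b)$ on $(0,T)$. This is clear for types (B) and (P). For types (C) and (K) we have $y'(T)=0$ and $y''(T)\ge0$, so $qy(T)\le\rho(T)\le q$.

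We first show that the arc on which $2\le y\le3$ is close to the $y$-axis. Put $N^+=\max(N,0)$. On $(0,t_0)$ we have $N\le-2\alpha'$, by (\ref{alphav}). By Lemma \ref{signs} and (\ref{alpha}), we have $-\pi<\alpha<0$ and $N\le-\alpha'$ on the subinterval of $(t_0,T)$ where $N>0$. Thus
\begin{equation}\label{area}
\int_0^TN^+\,dt\le2\pi.
\end{equation}
Since $(x/y)'=N/y^2$, for $0<t<T$ we get
\begin{equation}\label{slope}
\frac{x(t)}{y(t)}\le\int_0^t\frac{N^+}{y^2}\le\frac{2\pi}{y(t)^2}.
\end{equation}
In particular, $x\le\pi$ as long as $y\ge2$.

At the times in $(0,T)$ when $2\le y\le b/2$ and $N>0$, the inequality $W\le W(0)$ gives
$$N\le qb^2e^{(r^2-b^2)/2}\le\varepsilon_b:=qb^2e^{\pi^2/2-3b^2/8}.$$
At these times $yx'=N+xy'$ implies $|x'|\le\frac12\varepsilon_b+\frac\pi2|y'|$. Hence
$$4\le\rho\le|x'|+|y'|\le\frac{\varepsilon_b}2+\left(1+\frac\pi2\right)|y'|,$$
and so $|y'|\ge1$ if $b$ is large. The set of these times therefore has measure at most $b/2$. Splitting the integral in (\ref{slope}) at $y=b/2$ and using (\ref{area}), we conclude that
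\begin{equation}\label{thin}
\frac xy\le\frac{8\pi}{b^2}+\frac{b\,\varepsilon_b}8\qquad\text{where }2\le y\le3.
\end{equation}

Suppose now that there are values $b_j\to\infty$, none of type (A), and write $\gamma_{b_j}=(x_j,y_j)$. We apply the mean value theorem to $x_j$ as a function of $y_j\in[2,3]$. By (\ref{thin}) there are times $s_j\in(0,T(b_j))$ such that
$$y_j(s_j)\in[2,3],\qquad x_j(s_j)\to0,\qquad x_j'(s_j)/y_j'(s_j)\to0.$$
By (\ref{conformal}), along a subsequence $(x_j,y_j,x_j',y_j')(s_j)\to(0,a,0,-qa)$ with $a>0$. So the curves $\gamma_{b_j}(s_j+t)$ converge smoothly on compact intervals to the solution
$$(\bar x(t),\bar y(t))=(0,ae^{-qt})$$
of (\ref{ode}). Since $y_j(0)\to\infty$, we have $s_j\to\infty$. We also have $T(b_j)-s_j\to\infty$. Indeed, if $T(b_j)$ is finite then $y_j$ or $y_j'$ vanishes there, whereas $\bar y$ and $\bar y'$ have no zeros. Thus $x_j(s_j+t)$ is positive on intervals that exhaust $\mathbb R$.

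Divide $x_j(s_j+t)$ by $(x_j(s_j)^2+x_j'(s_j)^2)^{1/2}$. A subsequence converges to a nontrivial solution $\xi\ge0$ of
$$\xi''=\bar y\bar y'\xi'+(1-q^2\bar y^2)\xi$$
on $\mathbb R$. Its zeros would be simple, so $\xi>0$. Put $\eta=\xi/\bar y$ and $m=\bar y^2e^{-\bar y^2/2}$, so that $\eta>0$ and $0<m<1$. The computation that gave (\ref{N}) now gives
$$(m\eta')'=-(q^2-1)m\eta<0.$$
In particular $m\eta'$ is nonzero at some time. If it equals $-\varepsilon<0$ there, then $\eta'\le-\varepsilon$ at all later times. If it equals $\varepsilon>0$, then $\eta'\ge\varepsilon$ at all earlier times. Either case contradicts $\eta>0$.
\end{proof}

\begin{thm}\label{profiles}
For every integer $q\ge2$ there are values $b_P,b_K>\sqrt2$ of types $(\mathrm P)$ and $(\mathrm K)$, respectively.
\end{thm}

\begin{proof}
Let $\mathcal A$ and $\mathcal B$ be the sets of values of types (A) and (B). Define
$$b_P=\sup\{b>\sqrt2:[\sqrt2,b)\subset\mathcal B\},\qquad b_K=\inf\{b\ge\sqrt2:(b,\infty)\subset\mathcal A\}.$$
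By Lemmas \ref{open}, \ref{circle} and \ref{large}, both numbers lie in $(\sqrt2,\infty)$. They are boundary points of $\mathcal B$ and $\mathcal A$, respectively. The types (A), (B), (C) define disjoint open sets, so neither number has one of these types. By Lemma \ref{open}, $b_P$ does not have type (K), and $b_K$ does not have type (P).
\end{proof}

\section{Closed self-shrinkers}

\begin{prop}\label{extension}
Let $b$ have type $(\mathrm P)$. Then (\ref{ansatz}) extends to a smooth self-shrinking immersion of the sphere obtained by adding the poles $t=\pm\infty$ to the cylinder. Both poles are mapped to the origin.
\end{prop}

\begin{proof}
Near the pole $t=\infty$ we use the conformal coordinate $z=u_1+iu_2=e^{-t+i\varphi}$, and we set $F=0$ at $z=0$. By Lemma \ref{origin},
\begin{equation}\label{tangent}
F=(cz,0)+o(|z|),\qquad|F_{u_1}|=|F_{u_2}|=e^t\rho\to c\quad\text{as }z\to0.
\end{equation}
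So $F$ is Lipschitz near $z=0$. The right-hand side of (\ref{pde}), written in the coordinates $(u_1,u_2)$, is a polynomial in $F$ and its first derivatives, and hence is bounded. The equation holds in the sense of distributions across $z=0$, because cutting off a disc of radius $\varepsilon$ produces an error $O(\varepsilon)$. By elliptic regularity $F\in C^{1,\mu}$ for every $\mu<1$, and Schauder estimates then give $F\in C^\infty$. By (\ref{tangent}), $F$ is an immersion at $z=0$. The other pole is treated by the symmetry in Proposition \ref{basic}.
\end{proof}

We can now answer the first question of the introduction.

\begin{thm}\label{embedded}
There are smooth embeddings of the projective plane and of the Klein bottle into $\mathbb R^4$ that satisfy $\vec H=-F^\perp$.
\end{thm}

\begin{proof}
Take $q=2$. Since $x$ is odd and $y$ is even,
\begin{equation}\label{inv1}
F(-t,\varphi+\pi)=F(t,\varphi).
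\end{equation}

Let $b=b_P$. The involution $(t,\varphi)\mapsto(-t,\varphi+\pi)$ is the antipodal map of the sphere in Proposition \ref{extension}. So $F$ descends to a self-shrinking immersion of the projective plane, which we regard as the hemisphere $0\le t\le\infty$ with $(0,\varphi)$ identified with $(0,\varphi+\pi)$. The modulus of the second coordinate of $F$ is $y$, which decreases strictly from $b$ to $0$. So the point $F(t,\varphi)$ determines $t$. If $0<t<\infty$, then $x>0$ and the first coordinate determines $\varphi$. If $t=0$, the second coordinate $be^{2i\varphi}$ determines $\varphi$ modulo $\pi$. Thus the immersion is injective, and it is an embedding because the surface is compact.

Let $b=b_K$. Since $x(T)=y'(T)=0$, uniqueness for (\ref{ode}) gives $x(2T-t)=-x(t)$ and $y(2T-t)=y(t)$. Hence
\begin{equation}\label{inv2}
F(2T-t,\varphi+\pi)=F(t,\varphi).
\end{equation}
The involutions in (\ref{inv1}) and (\ref{inv2}) generate a group that acts freely and properly discontinuously on the cylinder. The quotient is the annulus $0\le t\le T$ with antipodal points identified on each boundary circle, that is, a Klein bottle. The function $y$ is positive and strictly decreasing on $[0,T]$, and $x>0$ on $(0,T)$. So the argument above shows that the induced immersion is an embedding.
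\end{proof}

For the second question we compute the degrees of the two components of the Gauss map.

\begin{thm}\label{spheres}
For every integer $q\ge2$ there is a smooth self-shrinking immersion $F_q:S^2\to\mathbb R^4$ whose image lies in no affine hyperplane, and for which
$$\deg g_1=q+1,\qquad\deg g_2=1-q,\qquad\chi^\perp(F_q)=2q.$$
If $q$ is even, then $F_q$ factors through an immersion of the projective plane.
\end{thm}

\begin{proof}
Let $F_q$ be the immersion given by Proposition \ref{extension} for $b=b_P$. The functions $1$, $x\cos\varphi$, $x\sin\varphi$, $y\cos q\varphi$, $y\sin q\varphi$ are linearly independent. So the image lies in no affine hyperplane. If $q$ is even, then (\ref{inv1}) holds, which gives the last assertion.

The functions
$$\cos\alpha=\frac{xx'-qyy'}{\rho^2},\qquad\cos\beta=\frac{xx'+qyy'}{\rho^2}$$
are odd in $t$. By Lemma \ref{origin} both tend to $-1$ as $t\to\infty$. Integrating the pulled back area forms with the help of Proposition \ref{gauss}, we get
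\begin{align*}
|\deg g_1|&=\frac{q+1}2\left|\int_{-\infty}^\infty\beta'\sin\beta\,dt\right|=q+1,\\
|\deg g_2|&=\frac{q-1}2\left|\int_{-\infty}^\infty\alpha'\sin\alpha\,dt\right|=q-1.
\end{align*}
By (\ref{degrees}) the sum of the degrees is $2$. Since $q\ge2$, this forces $\deg g_1=q+1$ and $\deg g_2=1-q$. The second formula in (\ref{degrees}) gives $\chi^\perp(F_q)=2q$.
\end{proof}

\begin{cor}\label{classes}
Every immersion $F:S^2\to\mathbb R^4$ with $\chi^\perp(F)\neq\pm2$ is regularly homotopic to a self-shrinker.
\end{cor}

\begin{proof}
The round sphere of radius $\sqrt2$, centered at the origin of a linear hyperplane, is a self-shrinker with normal Euler number $0$. The immersions $F_q$ and their mirror images realize all even numbers of absolute value at least $4$. Smale's theorem completes the proof.
\end{proof}

The missing classes would correspond to $q=1$, where our construction fails. In that case $W$ is a positive constant by (\ref{N}), so $\gamma_b$ cannot tend to the origin.

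Finally, we place the surfaces of Theorem \ref{embedded} beside the explicit members of the same family.

\medskip

\noindent{\bf Example 1.} Let $q=2$. For $b=1/\sqrt2$ the profile curve is the hyperbola
$$x=\sinh(\sqrt2\,t),\qquad y=\frac1{\sqrt2}\cosh(\sqrt2\,t),$$
and the surface is the M\"obius band of Lee and Wang \cite{LW1}. Here $\alpha\equiv\pi/2$ and $v\equiv1$. Thus $g_2$ never leaves the equator, and the curve escapes to infinity. This shows that Proposition \ref{pole} needs a lower bound on $b$.

For $b=\sqrt2$ the profile curve is the circle of Lemma \ref{circle}. The surface is Lawson's immersed minimal Klein bottle \cite{La} in the $3$-sphere of radius $\sqrt2$. As $b$ increases from $\sqrt2$, the first value at which the curve fails to descend to the positive $x$-axis is $b_P$, and it gives the embedded projective plane. The largest value at which it fails to return to the $y$-axis while still descending is $b_K$, and it gives the embedded Klein bottle. Since $|\vec H|=|N|/\rho$, Lemma \ref{origin} shows that the mean curvature vector of the projective plane vanishes at exactly one point, the origin.

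\end{document}
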